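\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\spec}{\mathsf{spec}}
\newcommand{\reg}{\mathtt{reg}}
\newcommand{\std}{\mathtt{std}}
\newcommand{\plog}{\operatorname{polylog}N}
\newcommand{\bi}{{\bar\imath}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
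\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\hS}{\widehat{\mathcal{S}}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Op}{O_\prec}

\begin{document}
\title{Fully $X$-Ramanujan lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be an additive product graph, for instance the universal cover of a finite graph or a free product of finite vertex-transitive graphs. Mohanty and O'Donnell showed that the associated finite base graph has lifts whose new eigenvalues are at most the spectral radius $\rho(X)$. We show that for every sufficiently large $N$ there is an $N$-lift whose new eigenvalues all lie in the spectrum of $X$ itself. Both ends of the spectrum and all of its gaps are respected, with no error term. This proves the two-sided form of Clark's conjecture on lifts of arbitrary finite graphs. More generally, every self-adjoint matrix polynomial over a free group can be evaluated at $N\times N$ permutation matrices so that its nontrivial spectrum is contained in its spectrum in the regular representation. The theorem of Bordenave and Collins gives this containment up to an additive~$\varepsilon$. The proof builds the permutations by a random pairing process, which is given a slight bias during one window of time.
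\end{abstract}

\section{Introduction}

Consider the infinite $(3,4)$-biregular tree. Its spectrum consists of $0$ and the two intervals $\pm[\sqrt3-\sqrt2,\sqrt3+\sqrt2]$. A finite $(3,4)$-biregular graph has the trivial eigenvalues $\pm\sqrt{12}$, and one would like all the others to lie in the spectrum of the tree. Interlacing polynomials~\cite{MSS15} give infinitely many such graphs respecting the outer bound $\sqrt3+\sqrt2$. Random lifts~\cite{BC19} respect both the outer and the inner bound up to any fixed $\varepsilon>0$. We will show that infinitely many respect both bounds exactly.

For an example that is not a tree, take the free product $X=C_4*C_4*C_4$. Mohanty and O'Donnell~\cite{MO20} found infinitely many finite quotients of $X$ with second eigenvalue at most $\rho(X)$. Their method controls one end of the spectrum at a time. We will obtain infinitely many quotients in which every eigenvalue other than the degree is at most $\rho(X)$ in absolute value.

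\paragraph{Motivations.} Mixing and discrepancy bounds depend on both ends of the spectrum. For biregular graphs, the inner bound is tied to the Riemann Hypothesis for the zeta function of the graph~\cite{Has89}. A further motivation is strong convergence, which says that permutation representations of a free group can approach the norms of the regular representation. We show that, on any finite list of matrix polynomials, they need not exceed those norms at all.

\section{Fully $X$-Ramanujan lifts}

Graphs may have parallel edges and are identified with their adjacency operators. We begin with two definitions from~\cite{MO20}.

\begin{definition}
Let $A_1,\dots,A_r$ be simple graphs (\emph{atoms}) on a finite set $V$. Assume that each is nonempty and connected once its isolated vertices are removed, and that the \emph{sum graph} $A_1+\dots+A_r$ is connected. Fix $v_1\in V$. The vertices of the \emph{additive product} $X$ are the strings $v_1C_1v_2\cdots C_lv_{l+1}$ in which $C_i\ne C_{i+1}$, and $v_i,v_{i+1}$ are distinct non-isolated vertices of $A_{C_i}$. For each edge $\{u,v\}$ of $A_C$, the string $sCv$ is joined to $sCu$, and a string $s$ ending in $u$ is joined to $sCv$, whenever these strings are vertices. Up to isomorphism, $X$ does not depend on $v_1$.
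\end{definition}

If the atoms are the single edges of a graph, then $X$ is its universal cover. Free products of finite vertex-transitive graphs are also additive products~\cite{MO20}.

\begin{definition}
An \emph{additive $N$-lift} of the sum graph is given by permutations $Q_{C,v}\in\mathfrak S_N$. Its vertex set is $V\times[N]$, and an edge $\{u,v\}$ of $A_C$ joins $(u,a)$ to $(v,a')$ when $Q_{C,u}a=Q_{C,v}a'$. Its \emph{new} eigenvalues are those on the functions summing to zero on every fiber. We call the lift \emph{fully $X$-Ramanujan} if they all lie in $\spec(X)$.
\end{definition}

The word ``fully'' is adapted from O'Donnell and Wu~\cite{OW20}.

\subsection{One-sided and approximate theorems}

The following extends results of Marcus--Spielman--Srivastava~\cite{MSS15} and Hall--Puder--Sawin~\cite{HPS18} on universal covers.

\begin{theorem}[Mohanty--O'Donnell]\label{thm:MO}
For every $N$, some additive $N$-lift has all new eigenvalues in $(-\infty,\rho(X)]$.
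\end{theorem}

A \emph{matrix polynomial} is a finite sum $P=\sum_g a_g\,g$ over the free group $\F_d$, with $a_g\in\C^{k\times k}$. It is \emph{self-adjoint} if $a_{g^{-1}}=a_g^\dagger$. For a unitary representation $\pi$ put $\pi(P)=\sum_g a_g\otimes\pi(g)$. We write $\reg$ for the regular representation. A tuple $\sigma\in\mathfrak S_N^d$ defines a representation $\std_\sigma$ on $\mathbf 1^\perp\subset\C^N$.

\begin{theorem}[Bordenave--Collins~\cite{BC19}]
Fix a self-adjoint $P$ and $\varepsilon>0$. For uniformly random $\sigma$, with probability $1-o(1)$, the spectrum of $\std_\sigma(P)$ lies within distance $\varepsilon$ of the spectrum of $\reg(P)$.
\end{theorem}

This was derandomized in~\cite{OW20}. Quantitative versions appear in~\cite{CGTV}, and a local law for random lifts in~\cite{HX26}. These results all leave an error at the spectral edges.

\subsection{Exact two-sided theorems}

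Arithmetic constructions give two-sided Ramanujan graphs of special degrees~\cite{LPS88,Mar88}, and Ramanujan bigraphs of special bidegrees~\cite{EFMP}. Huang, McKenzie and Yau~\cite{HMY24} proved that a random regular graph of any fixed degree at least $3$ is two-sided Ramanujan with probability about $0.69$. A recent OpenAI preprint~\cite{OAI26} gives a deterministic polynomial-time construction in every such degree. For arbitrary base graphs there is the following conjecture.

\begin{conjecture}[Clark~\cite{Cla07}]\label{conj:clark}
Every finite connected graph has infinitely many lifts whose new eigenvalues are bounded in absolute value by the spectral radius of its universal cover.
\end{conjecture}

Bilu and Linial~\cite{BL06} conjectured that $2$-lifts suffice for regular graphs. Xu~\cite{Xu26} disproved this, and asked whether every regular graph has such a lift of some degree at least $2$. O'Donnell and Wu~\cite{OW20} record as open the existence of infinite biregular families that respect both the inner and the outer bound.

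\subsection{Our work and technical overview}

\begin{theorem}\label{thm:lifts}
Let $X$ be the additive product of $A_1,\dots,A_r$. For every sufficiently large $N$, the sum graph has a fully $X$-Ramanujan additive $N$-lift. If the largest eigenvalue of the sum graph exceeds $\rho(X)$, this lift is connected and is covered by $X$.
\end{theorem}

This is a special case of the following.

\begin{theorem}\label{thm:main}
For every self-adjoint matrix polynomial $P$ over $\F_d$ there is an $N_0$ such that for each $N\ge N_0$, some $\sigma\in\mathfrak S_N^d$ satisfies
\[
\spec(\std_\sigma(P))\subseteq\spec(\reg(P)).
\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm:lifts} proves Conjecture~\ref{conj:clark} and answers Xu's question. Unlike Theorem~\ref{thm:MO}, it needs $N$ to be large. Some such restriction is necessary, since Xu's example rules out $N=2$.
\end{remark}

In Section~\ref{sec:soft} we reduce Theorem~\ref{thm:main} to keeping one linear polynomial $H$ positive. We arrange that its Green function stays bounded at the bottom of the spectrum, so no assumption on the shape of the spectral edges is needed.

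We then reveal the permutations a few values at a time. Each unmatched half-edge is replaced by the effect of an infinite tree, computed for $H+\delta$ with $\delta$ a little above $N^{-2/3}$. We follow the inverse of the resulting operator on the unmatched half-edges. The shift by $\delta$ makes this matrix eventually approach the identity. The price is an error of order $\delta$ in its mean diagonal, and this error grows with time. Sections~\ref{sec:process}--\ref{sec:bounds} set up the process and control everything except this error. In Section~\ref{sec:steer} we remove the harmful part of the error by biasing the choice of edges. The main point there is that the earlier random steps make the bias effective in every direction in which the error can grow.

The closest precedent is~\cite{OAI26}, which treats the adjacency matrix of a regular graph. That paper already pairs half-edges while keeping positive matrices at several shifts down to $N^{-2/3+a}$, and updates their inverses on zero-sum vectors by the Woodbury formula. It then removes the spectral excess of the completed graph by biased switchings. Section~\ref{sec:ports} is a matrix-valued version of its pairing algebra, although we use none of its results. What allows arbitrary polynomials here is the reduction to soft pencils, the uniform bounds of Lemma~\ref{lem:transfer}, and the steering argument. The linearization we use is standard~\cite{Pis18,BC19}, and the decomposition~\eqref{eq:decomp} is in the spirit of Lehner's norm formula~\cite{Leh99}.

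Throughout, $\|\cdot\|$ is the operator norm and $\|\cdot\|_j$ is the Schatten $j$-norm. Constants in $\lesssim$ and $O(\cdot)$ may depend on the polynomial and on fixed exponents.

\section{Soft pencils}\label{sec:soft}

In this section we work on the infinite tree. Index the generators and their inverses by \emph{types} $i\in[2d]$, so that $g_1,\dots,g_d$ generate and $g_\bi=g_i^{-1}$. We take $(\reg(g)f)(v)=f(vg)$.

\begin{definition}
A \emph{pencil} is a self-adjoint matrix polynomial $H=a_0+\sum_{i\in[2d]}a_ig_i$. It is \emph{soft} if there is $c_0>0$ with $\ip f{\reg(H)f}\ge c_0|f(e)|^2$ for all $f\in\ell^2(\F_d;\C^k)$.
\end{definition}

Suppose $\reg(H)\succeq0$ and $z>0$. Put $\sG=(\reg(H)+z)^{-1}$ and $h=h_z=\sG(e,e)^{-1}$. Let $\gamma_i=a_i\sG^{(i)}(g_i,g_i)a_i^\dagger$, where $\sG^{(i)}$ is the inverse of the restriction of $\reg(H)+z$ to words beginning with $g_i$. Each $\gamma_i$ is positive semidefinite and decreasing in $z$. Schur complements give
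\[
a_0+z=h+\sum_i\gamma_i,\qquad \gamma_i=a_i(h+\gamma_\bi)^{-1}a_i^\dagger .
\]
Regard $\Delta_i=\left(\begin{smallmatrix}\gamma_i&a_i\\a_i^\dagger&\gamma_\bi\end{smallmatrix}\right)$ as a quadratic form on pairs $(x,y)$. The two identities show, for every unitary representation $\pi$, that
\begin{equation}\label{eq:decomp}
\ip f{(\pi(H)+z)f}=\ip f{hf}+\sum_{i\le d}\Delta_i(f,\pi(g_i)f),\qquad
\Delta_i(x,y)\ge-\min\{\ip x{hx},\ip y{hy}\}.
\end{equation}
The matrices $h,\gamma_i$ have limits as $z\downarrow0$, and \eqref{eq:decomp} persists at $z=0$.

\begin{proposition}\label{prop:reduce}
For every self-adjoint matrix polynomial $P$ there is a soft pencil $H$ such that, for every finite-dimensional unitary $\pi$, the inequality $\pi(H)\succeq0$ implies $\spec(\pi(P))\subseteq\spec(\reg(P))$.
\end{proposition}

\begin{proof}
Pimsner and Voiculescu~\cite{PV82} proved that the canonical faithful trace on $M_k(C_r^*(\F_d))$, normalized to have total mass $k$, is an integer on every projection. Hence $\spec(\reg(P))$ is a disjoint union of at most $k$ intervals $[l_j,l_j']$, some of which may be points. The polynomial $-\prod_j(y-l_j)(y-l_j')$ is nonnegative exactly on this union. Let $Q$ be its value at $P$. Then $\reg(Q)\succeq0$, and $\pi(Q)\succeq0$ implies the desired inclusion.

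Suppose $Q$ has degree $j\ge2$, and let $S$ be the ball of radius $\lceil j/2\rceil$ in $\F_d$. Write $-Q=\sum_{g,g'\in S}c_{gg'}g^{-1}g'$ with $(c_{gg'})$ a Hermitian block matrix. Add a multiple of the identity to make this matrix positive, and factor it. This gives $\theta-Q=y^\dagger y$ for a scalar $\theta$ and a rectangular polynomial $y$ supported on $S$. So $Q$ is positive semidefinite in exactly the same representations as $\left(\begin{smallmatrix}\theta&y^\dagger\\y&1\end{smallmatrix}\right)$. Repeating, we may assume that $Q$ is a pencil.

Apply \eqref{eq:decomp} to $Q$ at $z=0$. If $h=0$, then $\pi(Q)\succeq0$ always, and we take $H=1$. Otherwise, for $x,y$ in the range of $h$, let $\Delta_i'(x,y)$ be the infimum of $\Delta_i$ over $(x,y)+(\ker h)^2$. By \eqref{eq:decomp} it is finite. It is therefore a quadratic form (a Schur complement), and it obeys the same lower bound. Let $H$ be the pencil on the range of $h$ defined by the right side of the identity in \eqref{eq:decomp}, with $\Delta'_i$ in place of $\Delta_i$. Then $\pi(H)\succeq0$ implies $\pi(Q)\succeq0$. On the tree, group each edge term with the vertex term of its endpoint farther from $e$. Each group is nonnegative, so $\ip f{\reg(H)f}\ge\ip{f(e)}{hf(e)}$ and $H$ is soft.
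\end{proof}

\subsection{The transfer operator}

From now on $H$ is a fixed soft pencil and $0\le z\le1$. For $z>0$, the number $\ip x{h_zx}$ is the minimum of $\ip f{(\reg(H)+z)f}$ subject to $f(e)=x$. Thus $h_z$ and $h_z^{-1}$ are uniformly bounded. Put
\[
t_i=h^{1/2}\sG(e,g_i)h^{1/2}=-h^{-1/2}a_i(h+\gamma_\bi)^{-1}h^{1/2},
\]
using the last expression at $z=0$. Then $t_\bi=t_i^\dagger$. Let $T$ be the Hermitian matrix on $\C^{2d}\otimes\C^k$ with $t_i$ in block $(i,\bi)$ and zeros elsewhere. Let $\Delta=\bigoplus_{i\le d}\Delta_i$ on the same space. The restriction of $\sG$ to $\{e,g_i\}$ has inverse $(h\oplus h)+\Delta_i$, so
\begin{equation}\label{eq:T}
1+h^{-1/2}\Delta h^{-1/2}=(1+T)^{-1}\succ0 .
\end{equation}
The left side is bounded and $T$ has symmetric spectrum. Hence $\|T\|\le t_{\max}<1$, uniformly in $z$.

\begin{definition}
Let $\cB$ be the space of Hermitian block-diagonal matrices $Y=(Y_i)_{i\in[2d]}$, with $\ip Y{Y'}=\tr YY'$. Define self-adjoint maps on $\cB$ by $\cT Y=TYT$ and $(\cS Y)_i=\sum_{i'\ne i}Y_{i'}$. The \emph{transfer operator} is $\cL=\cL^{(z)}=\cS\cT$. For $0<s\le1$ put
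\[
\cN_s=s\sum_{j\ge0}(1-s)^j\cL^j,\qquad \cS_s=\cN_s\cS,\qquad \cL_s=\cN_s\cL=\cS_s\cT .
\]
All these maps are \emph{positive}: they preserve positive semidefiniteness.
\end{definition}

\begin{lemma}\label{lem:transfer}
There is a positive idempotent map $\cP$ on $\cB$, possibly zero, such that for $0<z,s\le1$:
\begin{enumerate}
\item[(a)] $\|\cN_s\|\lesssim\min\{1,\ s z^{-1/2}\log(2/z)\}$;
\item[(b)] $\|h_z-h_0\|+\|\cL^{(z)}-\cL^{(0)}\|\lesssim\sqrt z\log(2/z)$;
\item[(c)] $\|\cL_s-\cP\|\lesssim s+s^{-1}\sqrt z\log(2/z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Green function of a tree factors along paths. For a reduced word $g=g_{i_1}\cdots g_{i_j}$ this gives $h^{1/2}\sG(e,g)h^{1/2}=t_{i_1}\cdots t_{i_j}=:t_g$. Also $(\cL^j1)_i$ is the sum of $t_gt_g^\dagger$ over words of length $j$ not beginning with $g_i$. So $\|\cL^j\|\asymp\sum_{|g|=j}\|\sG(e,g)\|^2$, and this is summable in $j$.

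For $0\le x<1$ let $Y=(1-x\cL)^{-1}1$ and $F(x)=x\tr\cT Y$. Then $F$ is nondecreasing, and $F\lesssim\|Y\|\le1+F$. Since $\cT\cL=\cL^*\cT$, we have $F'=\ip Y{\cT Y}$.

We claim that $F'\gtrsim\|Y\|^2$ whenever $\|Y\|$ exceeds some constant, uniformly in $x$ and $z$. Otherwise, normalize and pass to a limit. This gives a nonzero $Y\succeq0$ with $Y=x\cS\cT Y$ and $\ip Y{\cT Y}=0$, for some $0<x\le1$ and some $T$ of norm at most $t_{\max}$. Writing $U=\cT Y$, we get $\sum_{i\ne i'}\tr U_iU_{i'}=0$. So the $U_i$ have orthogonal ranges, and $\|Y\|\le\max_i\|U_i\|\le t_{\max}^2\|Y\|$. This is a contradiction.

Thus $(-1/F)'\gtrsim1$ once $F$ is large. Since $F$ is finite on $[0,1)$, integration gives $F(x)\lesssim1/(1-x)$. This proves $\|\cN_s\|\lesssim1$.

Next we use the decay argument of~\cite{DMS84}. By Chebyshev approximation, $1/y$ is within $O(z^{-1}e^{-c_1j\sqrt z})$ of a polynomial of degree less than $j$ on $[z,\|\reg(H)\|+1]$. Hence $\|\cL^j\|\lesssim z^{-2}e^{-2c_1j\sqrt z}$. The terms of $\sum_j\cL^j1$ beyond $j_0=O(z^{-1/2}\log(2/z))$ sum to $O(1)$. The earlier terms sum to $O(j_0)$, by the bound on $\cN_{1/j_0}$. This proves (a). It also gives $\|\partial_z\sG(e,g)\|\le\|\sG^2(e,e)\|\lesssim z^{-1/2}\log(2/z)$, and (b) follows by integration.

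Letting $z\downarrow0$ shows that $\cN_s^{(0)}=s(1-(1-s)\cL^{(0)})^{-1}$ is a bounded rational function of $s\in(0,1]$. So it equals $\cP+O(s)$ for a positive map $\cP$. We have $\cL^{(0)}\cP=\cP$, and hence $\cP^2=\cP$. Part (c) follows from (b) and the identity $\cN_s-\cN_s^{(0)}=\frac{1-s}s\cN_s(\cL^{(z)}-\cL^{(0)})\cN_s^{(0)}$.
\end{proof}

\section{The pairing process}\label{sec:process}

\subsection{Ports and majorants}\label{sec:ports}

Give each element of $[N]$ one \emph{port} of each type. At \emph{time} $m$ there are $m+1$ free ports of each type, and $m$ decreases from $N-1$. A \emph{step} picks one free port $p_i$ of each type and sets $\sigma_i(p_\bi)=p_i$ for $i\le d$.

Let $W_i\subseteq\mathbb R^N$ be the $m$-dimensional space of zero-sum vectors on the free ports of type $i$. Put $\cH_m=\bigoplus_i\C^k\otimes W_i$. Matrices in $\cB$ act blockwise on $\cH_m$. For a free port $u$ of type $i$, let $v_u$ be the projection of the basis vector $e_u$ to $W_i$. We also view $v_u$ as a map $\C^k\to\cH_m$, so that $\sum_uv_uv_u^\dagger=1$. For an operator $G$ write
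\[
G_{uu'}=v_u^\dagger Gv_{u'},\qquad [G]=\Big(\frac1m\sum_{u\text{ of type }i}G_{uu}\Big)_{i\in[2d]} .
\]
For a step, let $w_i$ be the unit vector in the direction of $v_{p_i}$. Together these give an isometry $w:\C^{2d}\otimes\C^k\to\cH_m$. The operator $\Pi=1-ww^\dagger$ is the projection onto $\cH_{m-1}$. If a port $u$ of type $i$ stays free, its new vector is $\Pi v_u=v_u+v_{p_i}/m$.

Let $\cU=\bigoplus_{i\le d}\operatorname{Hom}_{\mathbb R}(W_\bi,W_i)$, with the Hilbert--Schmidt inner product. For $U\in\cU$, let $\widehat U$ be the Hermitian operator on $\cH_m$ with $t_i\otimes U_i$ in block $(i,\bi)$ and its adjoint in block $(\bi,i)$. For example, $wTw^\dagger=\widehat U$ for $U=(w_iw_\bi^{\mathsf T})_{i\le d}$.

Let $\iota:\cH_m\to\C^k\otimes\mathbf 1^\perp$ be the sum of the inclusions. Given a shift $z$ and a target $z'$, define
\[
H_m=h_z-z+z'+\sum_{\text{steps so far}}\iota w\Delta w^\dagger\iota^\dagger ,
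\]
where $\Delta$ is computed at $z$. For each $i$, the vectors $w_i$ of all the steps form an orthonormal basis of $\mathbf 1^\perp$, and $\sigma_i$ carries $w_\bi$ to $w_i$. So \eqref{eq:decomp} gives $H_0=\std_\sigma(H)+z'$.

\begin{definition}
A Hermitian operator $E$ on $\cH_m$ is a \emph{majorant} if $H_m\succ0$ and
\[
K:=h^{1/2}\iota^\dagger H_m^{-1}\iota h^{1/2}\preceq1+E .
\]
It is \emph{exact} if equality holds. In particular, every majorant satisfies $E\succeq-1$. Given a step, put
\begin{equation}\label{eq:update}
A=w^\dagger Ew,\qquad R=T(1-AT)^{-1},\qquad\Theta=wRw^\dagger,\qquad E'=\Pi(E+E\Theta E)\Pi .
\end{equation}
\end{definition}

\begin{lemma}\label{lem:update}
Let $E$ be a majorant.
\begin{enumerate}
\item[(a)] If $\|A\|\le1$, then $E'$ is a majorant at time $m-1$. It is exact if $E$ is.
\item[(b)] Complete the permutations in any way, and let $U_i:W_\bi\to W_i$ be the induced isometries. If $\|E\widehat UE\|<1$, then $H_0\succ0$.
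\end{enumerate}
\end{lemma}

\begin{proof}
Put $\widetilde\Delta=w((1+T)^{-1}-1)w^\dagger$. By \eqref{eq:T}, $H_{m-1}\succ0$ if and only if $1+K^{1/2}\widetilde\Delta K^{1/2}\succ0$. If we replace $K$ by $1+\theta E$, this last matrix has determinant $\det(1-\theta AT)/\det(1+T)$, which is nonzero for $0\le\theta\le1$. The matrix is positive definite at $\theta=0$, and hence at $\theta=1$. Positivity passes to $K$, because $K^{1/2}$ is $(1+E)^{1/2}$ times a contraction.

The new $K$ is the compression to $\cH_{m-1}$ of $(K^{-1}+\widetilde\Delta)^{-1}$, interpreted by continuity if $K$ is singular. This expression is monotone in $K$. By the Woodbury formula, its value at $1+E$ is $(1+E)+(1+E)\Theta(1+E)$, which compresses to $1+E'$. This proves (a).

For (b), use the first paragraph with $(1,\widehat U)$ in place of $(w,T)$. The matrix $1-\theta E\widehat U$ is invertible because $\|(E\widehat U)^2\|<1$.
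\end{proof}

\subsection{Parameters and good states}

Fix a small $c>0$, then an even integer $q\ge10/c$, then a much smaller $\varepsilon>0$. Set
\[
n=N^{1/3},\quad \xi=N^{1/100},\quad b=N^\varepsilon,\quad\eta=b^{-3},\quad s_*=\xi/n,\quad s_1=\xi^{10}/n,\quad\delta=(s_*\log N)^2 .
\]
We write $x\prec y$, or $x=\Op(y)$, if $|x|\le b^Cy$ for large $N$, with $C$ independent of $\varepsilon$. These losses are therefore smaller than any fixed power of $N^c$. The process runs while $s=m/(N-1)$ decreases from $1$ to $s_*^2$. We round $s_1$ and the final value of $s$ up to multiples of $1/(N-1)$. The \emph{window} is the range $s_1<s\le2s_1$.

We run three copies of \eqref{eq:update} with the same steps. Their values of $(z,z')$ are
\[
(\delta,0),\qquad(z_2,z_2)\ \text{ with } z_2=s_1^2\log^4N,\qquad(z_3,z_3)\ \text{ with } z_3=\log^{-2}N .
\]
All three start exact, with $(i,i')$ block equal to $(1_{i\ne i'}+O(\delta))\otimes1$. The last two serve only for comparison and always remain exact.

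Up to terms independent of $(z,z')$, the operator $H_m$ equals $z'-\sum_i\gamma_i\otimes\operatorname{proj}_{W_i}$. So it increases from each copy to the next. By Lemma~\ref{lem:transfer}(b), for copies $a<a'$ we get
\begin{equation}\label{eq:compare}
E^{(a)}=\sg E^{(a')}\sg^\dagger+(\sg\sg^\dagger-1)+\Omega,\qquad\Omega\succeq0,\qquad\|\sg-1\|\lesssim\sqrt{z_{a'}}\log(2/z_{a'}),
\end{equation}
where $\sg=h_{z_a}^{1/2}h_{z_{a'}}^{-1/2}$ and $z_1=\delta$.

Unless stated otherwise, $E,T,\cB,\cL$ and the related objects now denote direct sums over the three copies. All operators below respect this decomposition. We follow the statistics
\[
r_u=\|Ev_u\|_2^2,\quad \Psi=\sum_u\|E_{uu}\|_2^2,\quad D=[E],\quad \hS Y=[EYE],\quad\Phi_j=\|E\|_j^j .
\]
The map $\hS$ is positive and self-adjoint. The scales of these statistics are the following functions of $s$:
\[
\omega=\min\{1,s/s_*\},\quad\ell=\omega^2/s,\quad\lambda=N^c\ell,\quad\nu=n^2\omega^2/m,\quad\beta=n\omega+n\xi^4\min\{1,s/s_1\}.
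\]
Finally, let $L=N^c\xi^{25/2}$ in the window and $L=1$ elsewhere. Substitution and Lemma~\ref{lem:transfer}(a) give
\begin{equation}\label{eq:scales}
\begin{gathered}
\|\cN_s\|\lesssim\omega,\qquad \ell\ge1,\qquad \omega/s\le n/\xi,\qquad m\ge n,\qquad m\omega\gtrsim\xi^3,\qquad\nu\lesssim\omega/\xi,\\
\beta\lesssim\sqrt{m/\xi},\qquad L\le N^{-c}\lambda,\qquad L\lambda\le\sqrt{m\omega}/\xi .
\end{gathered}
\end{equation}

\begin{definition}
A state is \emph{good} if the following hold.
\begin{enumerate}
\item[(G1)] $r_u\le b$ for every free port $u$.
\item[(G2)] $\Psi\le b^3$, and $\|E_{uu}\|\le\eta$ for every free port $u$.
\item[(G3)] $\|mD\|\le\beta$.
\item[(G4)] $\|\hS-\cS_s\|\le\nu$.
\item[(G5)] $\Phi_3\le\bar\Phi_3:=N^{c/10}m\omega\ell$ and $\Phi_q\le\bar\Phi_q:=\lambda^q$.
\end{enumerate}
\end{definition}

The initial state is good. In a good state $\|E\|\le\lambda$, $\Phi_2\lesssim m\omega$, $\|D\|\lesssim(\xi m)^{-1/2}$ and $\lambda\|D\|\lesssim1/\xi$. Since $1+E\succeq0$, all entries satisfy $\|E_{uu'}\|\le1+2\eta$.

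\begin{fact}\label{fact:mu}
Let $\mu_u=\sum_{u'}\|E_{uu'}\|^4$ and $\bar\mu_m=\min\{1,s\log^2N\}+1/\log N$. In a good state, $\frac1m\sum_u\mu_u\lesssim\bar\mu_m$. Moreover $\sum_m\bar\mu_m/m\lesssim\log\log N$.
\end{fact}

\begin{proof}
Use \eqref{eq:compare} with $a'=3$. The diagonal entries of $\Omega$ are $O(\log^{-1/2}N)$. Since $\Omega\succeq0$, so are all its entries. Hence $\|E_{uu'}\|^4\lesssim\|E^{(3)}_{uu'}\|^2+\|E_{uu'}\|^2/\log N$. Sum over $u,u'$ and apply (G4) and Lemma~\ref{lem:transfer}(a). The last claim is immediate.
\end{proof}

\subsection{The law of a step}

Call a port $u$ \emph{dirty} if $\|E_{uu}\|>\eta^2$. Call it \emph{marked} if $\|E_{uu'}\|>\eta^2$ for some dirty $u'$, possibly $u$ itself. A step is \emph{allowed} if at most one $p_i$ is marked and, for all $i\ne i'$,
\[
\|E_{p_ip_{i'}}\|\le\eta^2,\qquad\max_u\|E_{up_i}\|\,\|E_{up_{i'}}\|\le\eta^2 .
\]
An allowed step from a good state has $\|A\|\le2\eta$, so Lemma~\ref{lem:update}(a) applies to it.

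Let $\Ex_0$ denote expectation over independent uniform $p_i$. By (G1) and (G2) there are $\Op(1)$ marked ports. Given $p_i$, the means of $\|E_{p_ip_{i'}}\|^2$ and $\sum_u\|E_{up_i}\|^2\|E_{up_{i'}}\|^2$ are $\Op(1/m)$. So a uniform step fails to be allowed with probability $\Op(1/m)$, even after conditioning on any one $p_i$.

Outside the window we take a uniformly random allowed step. The rule inside the window refers to the first copy only. Let $\Xi$ be the nearest point to $mD^{(1)}$ in the closed convex cone $\{\Xi:\cP\Xi\preceq0\}$. This cone contains $\ker\cP$ and all negative semidefinite matrices. Hence
\begin{equation}\label{eq:cone}
mD^{(1)}=\Xi+\zeta Y,\qquad\zeta\ge0,\qquad Y\in\cY:=\{Y\succeq0:\ \cP^*Y=Y,\ \|Y\|_2=1\},
\end{equation}
except that we put $Y=0$ if $\zeta=0$. In the window we take an allowed step with probability proportional to
\[
1-\kappa\varphi_Y,\qquad\text{where}\quad\varphi_Y=\tr(Tw^\dagger EYEw),\quad\kappa=\xi^{5/2}ns_1^2\le\xi^{-10}.
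\]
On reaching $s=s_1$ we perform a \emph{reset}: we add $-\cP\Xi/m\succeq0$ to $E^{(1)}$. It remains a majorant. From a good state, the added matrix has norm $O(m^{-1/2})$.

In a good state $|\varphi_Y|\prec1$, $\Ex_0\varphi_Y=0$ and $\Ex_0\varphi_Y^2\lesssim\Phi_4/m^2\lesssim\lambda^2/m$. Also $\kappa\lambda\lesssim L$ in the window. So at every time the step has a density $1+\psi$ with respect to the uniform law, where
\begin{equation}\label{eq:psi}
|\psi|\le1,\qquad\Ex_0\psi^2\prec L^2/m,\qquad\Ex_0\big[\,|\psi|\ \big|\ p_i\big]\le1/\xi\quad\text{for each }i.
\end{equation}
The next three sections prove the following.

\begin{proposition}\label{prop:good}
With probability $1-o(1)$, every state of the process is good.
\end{proposition}

\section{One-step estimates}\label{sec:step}

In this section the current state is good, $\Ex$ is expectation over the next step, and $\partial$ denotes the increment in that step. By \eqref{eq:psi}, any function $f$ of the step satisfies
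\begin{equation}\label{eq:change}
\Ex|f|\le2\Ex_0|f|,\qquad\Ex f=\Ex_0f+\Op\big(Lm^{-1/2}(\Ex_0|f|^2)^{1/2}\big).
\end{equation}
We use the first bound on error terms. We use the second on main terms, which are defined for all steps, allowed or not.

For an operator $G$, split $G_w=w^\dagger Gw$ into its block-diagonal part $G^{\rm d}$ and the rest $G^{\rm o}$. Under $\Ex_0$ the $w_i$ are independent, with mean $0$ and covariance $1/m$ times the identity. Therefore
\begin{equation}\label{eq:uniform}
\Ex_0G_w=[G],\quad\Ex_0\|G^{\rm o}\|^2\lesssim\frac{\|G\|_2^2}{m^2},\quad\Ex_0\|G_w\|^2\lesssim\frac{\|G\|_2^2}m,\quad\Ex_0\|G_w\|\lesssim\frac{\|G\|_1}m .
\end{equation}
Put $\alpha=\|A\|$, and let $\alpha_i$ be the norm of $A$ with its $(i,i)$ block set to zero. Then
\begin{equation}\label{eq:alpha}
\Ex_0\alpha^2\prec1/m,\qquad\Ex_0[\alpha_i^2\mid p_i]\lesssim(\Psi+b)/m\prec1/m .
\end{equation}
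We have $R=T+TAT+TARAT$. The $(i,i)$ block of the last term is $O(\alpha_i^2)$, because its outer factors involve only row and column $\bi$ of $A$. In particular $\|R_{ii}\|\lesssim\alpha_i$.

\begin{lemma}\label{lem:key}
For every $G$ determined by the current state,
\[
\Ex\tr\Theta G=\ip{\cT D}{[G]}+\Op(L\|G\|_2m^{-3/2}),\qquad\Ex|\tr\Theta G|^2\prec\|G\|_2^2/m^2 .
\]
The main term is $O(\|D\|\|G\|_1/m)$.
\end{lemma}

\begin{proof}
The expansion of $R$ gives
\[
\tr\Theta G=\tr TG^{\rm o}+\tr TE^{\rm d}TG^{\rm d}+O\Big(\alpha\|G^{\rm o}\|+\sum_i\alpha_i^2\|G^{\rm d}_{ii}\|\Big).
\]
Every term is $O(\|G^{\rm o}\|+\sum_i\alpha_i\|G^{\rm d}_{ii}\|)$. Since $G^{\rm d}_{ii}$ depends only on $p_i$, \eqref{eq:uniform} and \eqref{eq:alpha} give the second moment bound. They also bound the mean of the error term by $\Op(\|G\|_2m^{-3/2})$. The first two terms have $\Ex_0$-means $0$ and $\ip{\cT D}{[G]}$. Apply \eqref{eq:change}.
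\end{proof}

For $Y\in\cB$ write $\tau_j(Y)=\tr(YE)^j$, $G_j=E(YE)^j$ and $B_j=w^\dagger G_jw$. Thus $B_0=A$.

\begin{lemma}\label{lem:moments}
Let $\|Y\|\le1$. Then $\partial\tau_1=\varphi_Y+\Op(\alpha)$, and
\begin{align*}
\Ex\,\partial\tau_1&=\ip{\cT\hS Y-Y}D+\Op(L\lambda/m),&\Ex(\partial\tau_1)^2&\prec\lambda^2/m,\\
\Ex\,\partial\tau_2&=\ip{\cT\hS Y-2Y}{\hS Y}+\Op\big((\beta\lambda\omega+L\lambda^2+L\sqrt{m\omega})/m\big),&\Ex(\partial\tau_2)^2&\prec\lambda^4/m+\omega .
\end{align*}
For $j\in\{3,q\}$,
\[
\Ex\,\partial\tau_j=j\ip{\cT\hS Y-Y}{[G_{j-1}]}+O(N^{-c/20}\bar\Phi_j/m).
\]
\end{lemma}

\begin{proof}
Compute $\det(1-(Y+w(T-Y)w^\dagger)E)$ in two ways, as a formal series in $Y$. A Schur complement and the determinant formula for a low-rank update give
\[
\det(1-TA)\det(1-YE')=\det(1-YE)\det\Big(1-(T-Y)\sum_{j\ge0}B_j\Big).
\]
Taking logarithms and comparing degrees,
\begin{equation}\label{eq:log}
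\frac1j\,\partial\tau_j=\sum_{l\ge1}\frac1l\sum_{\substack{j_1+\dots+j_l=j\\ j_1,\dots,j_l\ge1}}\tr C_{j_1}\cdots C_{j_l},\qquad C_j=RB_j-(1+RA)YB_{j-1}.
\end{equation}
By (G1), $\|Ew\|\prec1$ and $\|B_1\|\prec1$. So
\begin{align*}
\partial\tau_1&=\tr\Theta G_1-\tr YA+O(\alpha^2),\\
\partial\tau_2&=2\tr\Theta G_2+\tr(TB_1)^2-2\tr YB_1+\Op(\alpha\|B_1\|+\alpha^2).
\end{align*}
Independence and \eqref{eq:uniform} give
\begin{equation}\label{eq:pair}
\Ex_0\tr TB_jTB_{j'}=\ip{\cT[G_j]}{[G_{j'}]}+O(\|G_j\|_2\|G_{j'}\|_2/m^2).
\end{equation}
The claims for $\tau_1,\tau_2$ now follow from Lemma~\ref{lem:key} and \eqref{eq:change}. Here we use $\|G_j\|_2\lesssim\lambda^j\sqrt m$, $\|G_2\|_1\lesssim\lambda m\omega$ and $\Ex_0\|B_1\|^2\prec\Ex_0\|B_1\|\lesssim\omega$.

For the higher moments, write $B_j=(Ew)^\dagger Q(Ew)$ with $Q=Y(EY)^{j-1}$. For $a\ge1$, Jensen's inequality gives $\|B_j\|^a\prec\tr w^\dagger E|Q|^aEw$. By H\"older's inequality for Schatten norms, the mean of this is at most $\Phi_{2+a(j-1)}/m$. Another use of H\"older's inequality gives, for $j_1,\dots,j_l\ge1$,
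\begin{equation}\label{eq:prod}
\Ex_0\|B_{j_1}\|\cdots\|B_{j_l}\|\prec\Phi_{2+(j_1-1)+\dots+(j_l-1)}/m .
\end{equation}
For $j\ge3$, we claim that \eqref{eq:log} equals
\[
\tr\Theta G_j-\tr YB_{j-1}+\frac12\sum_{a=1}^{j-1}\tr TB_aTB_{j-a}
\]
plus terms of mean absolute value $\Op((m\omega+\Phi_{j-1}+\sqrt{\Phi_{2j-2}})/m)$. Indeed, the terms bounded by $\alpha\|B_{j-1}\|$ or $\alpha\|B_a\|\|B_{j-a}\|$ are handled by Cauchy--Schwarz and \eqref{eq:prod}. Every other omitted term is $O(\alpha^2)$, or is bounded by \eqref{eq:prod} with an index between $2$ and $j-1$.

Apply Lemma~\ref{lem:key}, \eqref{eq:change} and \eqref{eq:pair}. The term $-\tr YB_{j-1}$ and the summands $a=1,j-1$ give the stated main term. By log-convexity of $\Phi$, the other inner products are $O(\Phi_3\Phi_{j-1}/m^2)$, and the errors in \eqref{eq:pair} are $O(\sqrt{\Phi_4\Phi_{2j}}/m^2)$. So $m$ times the total error is
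\[
\prec\ \|D\|\Phi_{j+1}+L\Big(1+\frac{\lambda^2}{\sqrt m}\Big)\sqrt{\Phi_{2j-2}}+m\omega+\Phi_{j-1}+1_{j>3}\frac{\Phi_3\Phi_{j-1}}m .
\]
For $j=3$ use $\Phi_4\lesssim\lambda^2m\omega$. For $j=q$ use $\Phi_{2q-2}\le\lambda^{2q-2}$ and $\Phi_{q-1}\lesssim m^{1/q}\lambda^{q-1}\le N^{c/10}\lambda^{q-1}$. In both cases $\|D\|\Phi_{j+1}\lesssim\bar\Phi_j/\xi$, and \eqref{eq:scales} shows that the display is $O(N^{-c/10}\bar\Phi_j)$.
\end{proof}

We will also need the update of $Z=EYE$. Since $\Pi Y\Pi=Y-wYw^\dagger$, we have $E'YE'=\Pi(Z+V)\Pi$, where
\begin{equation}\label{eq:V}
V=E\Theta Z+Z\Theta E+Ew\Sigma w^\dagger E,\qquad\Sigma=RB_1R-(1+RA)Y(1+AR).
\end{equation}
For bounded $Y$ we have $\Sigma=TB_1T-Y+O(\eta b)$.

\section{Bounds along the process}\label{sec:bounds}

Stop the process at its first state that is not good. We say that a bound holds \emph{whp} if, with probability $1-o(1)$, it holds at every state up to and including that one. To prove Proposition~\ref{prop:good}, it suffices to show that each of (G1)--(G5) holds whp. In this section we do so, except for (G3) after the reset.

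We use Doob's $L^2$ inequality and the following maximal inequality. If a nonnegative process starts at $f$ and has conditional drifts at most $e_m\ge0$, then it ever exceeds $y$ with probability at most $(f+\Ex\sum e_m)/y$.

The main terms in Lemma~\ref{lem:moments} are cancelled by letting $Y$ vary with time. Fix a terminal time $m_0$, with associated values $s_0,\omega_0$. For $m\ge m_0$ define
\begin{equation}\label{eq:J}
J_m=\cN_{s_0}\cN_s^{-1}=\frac{s_0}s+\Big(1-\frac{s_0}s\Big)\cL_{s_0},\qquad Y_m=J_m^*Y_{m_0}.
\end{equation}
The map $J_m$ is positive and has norm $O(\omega_0/\omega)$. On the \emph{block} $m_0\le m\le2m_0$ we have $J_m^*1\succeq\frac12$. There $J_m^{-1}$ is also bounded, by the same formula with $s$ and $s_0$ exchanged. We cover the process by $O(\log N)$ blocks, with $s_1$ and $2s_1$ among their endpoints.

Apply \eqref{eq:J} to two consecutive times $s'<s$. It gives $\cS_{s'}=\cS_s+(\cL_{s'}-1)\cS_s/m$ and $Y_m=Y_{m-1}+(\cL_{s'}^*-1)Y_{m-1}/m$. So in a good state,
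\begin{equation}\label{eq:weights}
Y_m-Y_{m-1}=\frac1m(\cT\hS-1)Y_{m-1}+O(\nu\|Y_{m-1}\|/m).
\end{equation}

\subsection{Traces}

\begin{lemma}\label{lem:traces}
Conditions (G4) and (G5) hold whp. Also, whp:
\begin{enumerate}
\item[(a)] $\|mD\|\lesssim n\xi^2\log^2N$ for $s\ge2s_1$, and $\|mD\|\lesssim n\xi^3$ up to the reset.
\item[(b)] On each block after the reset, $J_m(mD)$ differs by $o(n\omega_0)$ from its value just after the reset.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a block and $Y_{m_0}$ of norm $O(1)$. Consider $\tau_1(Y_m)=\ip{Y_{m_0}}{J_m(mD)}$. By Lemma~\ref{lem:moments} and \eqref{eq:weights}, its drift is $\Op(\frac{\omega_0}\omega(L\lambda+\nu\beta)/m)$. Its conditional variance is $\Op((\frac{\omega_0}\omega\lambda)^2/m)$. We have $(\lambda+\nu\beta)/\omega\lesssim N^cn/\xi$, and in the window $L\lambda\lesssim N^{2c}n\xi^{5/2}$. By Doob's inequality, with probability $1-O(1/b)$, the steps outside the window contribute $o(n\omega_0)$ and those inside contribute $O(n\xi^3\omega_0)$. Initially $\|mD\|\lesssim N\delta=n\xi^2\log^2N$. A union bound over the blocks and a basis of $\cB$ gives (a) and (b).

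For (G4), consider $m\ip{Y_m}{(\hS-\cS_s)Y_m}=\tau_2(Y_m)-m\ip{Y_m}{\cS_sY_m}$. The increment of $m\cS_s$ is $\cS_s\cT\cS_s-2\cS_s+O(\omega/m)$. By \eqref{eq:weights}, the terms of the drift that are linear in $\hS-\cS_s$ cancel. So the accumulated drift, and the standard deviation of the martingale part, are
\[
\prec\ \omega_0^2\max_{m\ge m_0}\frac{\beta\lambda\omega+L\lambda^2+L\sqrt{m\omega}+m\nu^2}{\omega^2}\ \lesssim\ \frac{n^2\omega_0^2}{\sqrt\xi}.
\]
The largest contribution is the third term, at $s=s_*^2$. The initial value is $O(N\delta\omega_0^2)$, and the reset contributes $O(\omega_0^2)$. Doob's inequality and polarization give (G4).

For (G5), take $Y_{m_0}=1$ and $j\in\{3,q\}$. Since $\bar\Phi_3\asymp N^{1+c/10}\omega^3$ and $\omega/s\le\omega_0/s_0$, we have $(\omega_0/\omega)^j\bar\Phi_j(m)\lesssim\bar\Phi_j(m_0)$. By Lemma~\ref{lem:moments} and \eqref{eq:weights}, the drift of $\tau_j(Y_m)$ is $O(N^{-c/20}\bar\Phi_j(m_0)/m)$. The initial value is $O(N\omega_0^j)$, and the reset changes it by $O(\omega_0^j(m^{-1/2}\Phi_{j-1}+1))$. Both are $O(N^{-c/20}\bar\Phi_j(m_0))$.

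Now $\tau_q(Y_m)\ge0$. Since $E\succeq-1$, the negative eigenvalues of $Y_m^{1/2}EY_m^{1/2}$ contribute at most $\|Y_m\|^3\Phi_2\lesssim N\omega_0^3$ in absolute value to $\tau_3(Y_m)$. This remains true at the stopping state, since a transition increases $\|E\|_2$ by at most $\Op(1)$. So the maximal inequality applies, after adding $O(N\omega_0^3)$ when $j=3$. It gives $\|Y_m^{1/2}EY_m^{1/2}\|_j^j=o(\bar\Phi_j(m_0))$ whp on all blocks. On the block $Y_m\succeq\frac12$, so (G5) follows.
\end{proof}

\subsection{Individual ports}

For a free port $u$, put $x=w^\dagger Ev_u$. Its block $x_i$ depends only on $p_i$, and
\[
\|x_i\|\le1+O(\eta),\qquad\Ex_0\|x_i\|^2\lesssim r_u/m,\qquad\Ex_0\|x_i\|^4\lesssim\mu_u/m\lesssim r_u/m .
\]
For $u$ of type $i$, we define increments at $u$ using the vector $v_u+v_{p_i}/m$ and the operators $E+E\Theta E$ and $Z+V$. These are the true increments whenever $u$ stays free.

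\begin{lemma}
Condition (G2) holds whp.
\end{lemma}

\begin{proof}
We have
\[
\partial E_{uu}=x^\dagger Rx+O(\|x\|/m+m^{-2}),\qquad\|x^\dagger Rx\|\lesssim\sum_{i\ne i'}\|x_i\|\|x_{i'}\|+\sum_i\alpha_i\|x_i\|^2 .
\]
By \eqref{eq:alpha} and Fact~\ref{fact:mu}, $\sum_u\Ex\|\partial E_{uu}\|^2\lesssim(b^2+\bar\mu_m\Psi)/m$. Next,
\[
\sum_u\tr(E_{uu}x^\dagger Rx)=\tr\Theta G\quad\text{for}\quad G=\sum_uEv_uE_{uu}v_u^\dagger E .
\]
Here $\|G\|_1\prec\sqrt m$ and $\|G\|_2\lesssim\lambda\sqrt{b\Psi}\prec\lambda$. By Lemma~\ref{lem:key}, this sum has mean $o(1/m)$. The $O(\|x\|/m+m^{-2})$ terms contribute $O((1+\sqrt{b\Psi})/m)$ to the drift of $\Psi$, and deleting ports only decreases $\Psi$. Therefore $\Ex\,\partial\Psi\lesssim(\bar\mu_m\Psi+b^2)/m$. The reset replaces $\Psi$ by at most $2\Psi+O(1)$. By Fact~\ref{fact:mu} and Gronwall's inequality, the stopped $\Psi$ has mean at most $b^2\plog$. The maximal inequality gives $\Psi\le b^3$ whp.

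For the second bound, an allowed step gives
\[
\partial E_{uu}=\sum_ix_i^\dagger t_iA_{\bi\bi}t_i^\dagger x_i+O(\eta^2),
\]
and all but at most one of the $x_i$ are $O(\eta)$. So every increment has norm at most $(t_{\max}^2+o(1))\eta$. Suppose $u$ is dirty. For each $i$, one of $p_i,p_\bi$ is unmarked, so one of $x_i,A_{\bi\bi}$ is $O(\eta^2)$. The increment is then $O(\eta^2)$.

By Lemma~\ref{lem:key}, each entry of $\partial E_{uu}$ has mean $\Op(1/(\xi m))$ and variance $\Op(m^{-2})$. Freedman's inequality~\cite{Fre75} says that a martingale starting at $0$, with increments at most $a$ in absolute value and total conditional variance at most $v$, leaves $[-y,y]$ with probability at most $2\exp(-y^2/(2v+2ay))$. Apply it with $a=O(\eta^2)$, $v\prec1/n$ and $y=\eta^{3/2}$. Whp, for all $u$, the running sum of the increments made while $u$ is dirty stays $o(\eta)$. The reset also contributes $o(\eta)$. Starting from the last time $u$ was not dirty, we get $\|E_{uu}\|\le(t_{\max}^2+o(1))\eta<\eta$.
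\end{proof}

\begin{lemma}
Condition (G1) holds whp.
\end{lemma}

\begin{proof}
Take any terminal time $m_0$ and $Y_{m_0}=1$. Put $\rho_u=\tr(EY_mE)_{uu}$. Then $0\le\rho_u\lesssim r_u$, and $\rho_u\ge r_u/2$ on the block. Use \eqref{eq:V} with $Y=Y_{m-1}$, and put $y=w^\dagger Zv_u$. We get
\begin{align*}
\partial\rho_u={}&2\re\tr x^\dagger Ry+\tr x^\dagger(TB_1T-Y)x-\tr\big(E(Y_m-Y)E\big)_{uu}\\
&+O(\eta b\|x\|^2)+\Op\big((\|x\|+\|y\|)/m+m^{-2}\big).
\end{align*}
Here $\|y\|\lesssim b$ and $\Ex_0\|y\|^2\prec\lambda^2/m$.

By Lemma~\ref{lem:key} with $G=Zv_uv_u^\dagger E$, the first term has mean and second moment $\Op(1/(\xi m))$. In the second term, the off-diagonal blocks of $B_1$ contribute $\Op(\lambda m^{-3/2})$ to the mean, by Cauchy--Schwarz. The rest of it has $\Ex_0$-mean $\frac1m\tr(E(\cT\hS Y-Y)E)_{uu}$. By \eqref{eq:weights}, this cancels the third term up to $O(b\nu/m)$. The second term is $O(b\sum_i\|x_i\|^2)$, so by the last bound in \eqref{eq:psi}, passing from $\Ex_0$ to $\Ex$ costs $\Op(1/(\xi m))$. Since $\eta b^2=1/b$, we conclude that
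\[
|\Ex\,\partial\rho_u|\lesssim1/(bm).
\]
The port $u$ is picked with probability $(1+O(1/\xi))/(m+1)$. In that case $\|x\|\lesssim\eta$, so $|\partial\rho_u|\lesssim1/b$.

For the higher moments we use
\begin{gather*}
|\partial\rho_u|\lesssim|\tr x^\dagger Ry|+\sum_i\|x_i\|^2(1+r_{p_\bi})+\Op(1/m),\\
|\tr x^\dagger Ry|\lesssim\sum_{i\ne i'}\|x_i\|\sqrt{r_ur_{p_{i'}}}+\eta b\|x\| .
\end{gather*}
Let $M_j=1+\frac1m\sum_ur_u^j$. Independence under $\Ex_0$, together with the second moment bound above, gives
\[
m\Ex|\partial\rho_u|^2\lesssim1+\mu_uM_2,\qquad m\Ex|\partial\rho_u|^j\lesssim1+\mu_uM_j+(1+r_u)^{j/2+1}M_{j/2}\quad(j\ge3).
\]
Put $\widetilde M_j=\frac1{m+1}\sum_u\rho_u^j$ for an integer $j\ge2$. Expand $(\rho_u+\partial\rho_u)^j$ to first order, with remainder $O(\rho_u^{j-2}|\partial\rho_u|^2+|\partial\rho_u|^j)$. The deletion of ports cancels the change of normalization up to $O(M_j/(\xi m))$. Thus
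\begin{equation}\label{eq:rows}
m\,\Ex\,\partial\widetilde M_j\lesssim\bar\mu_mM_j+1+1_{j\ge3}M_{j-1}M_{j-1/2}.
\end{equation}

We show by induction on $j$ that $M_j\le\plog$ whp. For $j\ge3$, also stop the process when $M_{j-1}$ exceeds its bound. By Young's inequality, the right side of \eqref{eq:rows} is then $O(\bar\mu_mM_j)+\plog$. The reset changes $\widetilde M_j$ by $O(M_j/b)$.

Let $f(m)$ be the mean of $M_j$ on arrival at time $m$, counted as $0$ if the process stopped earlier. Let $m_1$ be the time of the reset. At the terminal time $\rho_u=r_u$, so for every $m_0$,
\[
f(m_0)\lesssim\plog+\sum_{m>m_0}\Big(\frac{\bar\mu_m}m+\frac{1_{m=m_1}}b\Big)f(m).
\]
Gronwall's inequality and Fact~\ref{fact:mu} give $f\le\plog$. The maximal inequality for $\widetilde M_j$ on each block completes the induction. For a fixed $j>1/\varepsilon$ we obtain $\max_ur_u\le(mM_j)^{1/j}<b$.
\end{proof}

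\section{Steering}\label{sec:steer}

In this section we show that (G3) also holds after the reset. Until the last proof we consider only the first copy, at times $s_1\le s\le4s_1$ before the reset. Here
\begin{equation}\label{eq:window}
\omega=1,\quad m\asymp n^2\xi^{10},\quad\lambda\asymp N^cn\xi^{-10}\ge\xi^{23},\quad L\lambda^2\le m,\quad\|\cL_s-\cP\|+\|\hS\cT-\cP\|\lesssim\xi^{-8}.
\end{equation}
The last bound holds in good states, by Lemma~\ref{lem:transfer}(c) and (G4).

For Hermitian $G$, define $\Gamma G\in\cU$ by $\ip{\Gamma G}U=\tr\widehat UG$. Then $\|\Gamma G\|_2\lesssim\|G\|_2$. Under $\Ex_0$, the tuple $(w_iw_\bi^{\mathsf T})_i$ has mean zero and covariance $m^{-2}$ times the identity of $\cU$. So for $Y\in\cY$ and $Z=EYE$,
\[
\Ex_0\varphi_Y^2=F/m^2,\qquad\text{where}\quad F=F(Y)=\|\Gamma Z\|_2^2\lesssim m\lambda^2 .
\]
The bias is effective in direction $Y$ when $F(Y)$ is large. To prove that it is large, we first show that each step injects noise into $\Gamma Z$. Let $V_0=EwTw^\dagger Z+ZwTw^\dagger E$ be the leading part of \eqref{eq:V}.

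\begin{lemma}\label{lem:noise}
In a good state, $\Ex_0\|\Gamma V_0\|_2^2\gtrsim N^{-8c}\lambda^2$ for every $Y\in\cY$.
\end{lemma}

\begin{proof}
Split $E=E_{\rm hi}+E_{\rm lo}$ spectrally, where $E_{\rm hi}$ keeps the eigenvalues above $\lambda_0=N^{-c}/s$. Since $E\succeq-1$, we have $\|E_{\rm lo}\|\le\lambda_0$.

Use \eqref{eq:compare} with $(a,a')=(1,2)$. By (G4) and Lemma~\ref{lem:transfer}(a), $\|E-\Omega\|_2^2=o(m)$. By (G3), $\tr\Omega\lesssim\beta+m\sqrt{z_2}\log N\lesssim ms\log^3N$. Hence
\[
\|E_{\rm lo}\|_2^2=\tr E_{\rm lo}E\le\|E\|_2\|E-\Omega\|_2+\lambda_0\tr\Omega=o(m).
\]

The rank of $E_{\rm hi}$ is $O(m/\lambda_0^2)$. Take the real and imaginary parts of the components of vectors in its range. They span subspaces $W_i^0\subseteq W_i$ of dimension at most some $r\lesssim m/\lambda_0^2$. The projection $\Pi_0$ onto $\bigoplus_i\C^k\otimes W_i^0$ fixes $E_{\rm hi}$. Since $E\succeq E_{\rm hi}^2/\lambda-1$ and $r/m=o(1/\lambda)$, we get
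\[
[\Pi_0E\Pi_0]\succeq\frac{\hS1-o(1)}\lambda,\qquad0\preceq[\Pi_0Z\Pi_0]=\hS Y+o(1).
\]

Consider the bilinear form $\mathcal Q(U,U')=2\re\tr(\widehat{U'}E\widehat UZ)$ on $\cU$. Then $\Ex_0\|\Gamma V_0\|_2^2=\|\mathcal Q\|_2^2/m^2$. Restrict $\mathcal Q$ to $\bigoplus_{i\le d}\operatorname{Hom}(W_\bi^0,W_i^0)$, which has dimension at most $dr^2$. For a basis element $U=ef^{\mathsf T}$ in summand $i$,
\[
\tfrac12\mathcal Q(U,U)=\tr t_iE_{ff}t_i^\dagger Z_{ee}+\tr t_i^\dagger E_{ee}t_iZ_{ff}+2\re\tr t_iE_{fe}t_iZ_{fe},
\]
where the subscripts denote $k\times k$ entries in orthonormal bases of the $W_i^0$. So half the trace of the restriction is
\[
m^2\ip{\cT[\Pi_0E\Pi_0]}{[\Pi_0Z\Pi_0]}+O(\|E\|_2\|Z\|_2)\ \ge\ \frac{m^2}\lambda\big(\ip{\hS\cT\hS1}Y-o(1)\big).
\]
Here we used $\|E\|_2\|Z\|_2\lesssim m\lambda=o(m^2/\lambda)$. Since $1\succeq\cT1$, \eqref{eq:window} gives
\[
\ip{\hS\cT\hS1}Y\ge\ip{(\hS\cT)^21}Y=\ip{\cP1}Y+o(1)=\tr Y+o(1)\ge1-o(1).
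\]
By Cauchy--Schwarz, $\|\mathcal Q\|_2\gtrsim m^2/(\lambda r)\gtrsim N^{-4c}m\lambda$.
\end{proof}

We will use the next fact twice. It follows by considering the last time the process was at least~$y$.

\begin{fact}\label{fact:barrier}
Suppose a real process starts at $f$ and has drift at least $a>0$ whenever it is below $y$. Suppose its jumps and its martingale part are at most $y'$ in absolute value. Then after $t$ steps it is at least $\min\{y,f+at\}-3y'$.
\end{fact}

\begin{lemma}\label{lem:F}
Whp, $F(Y)\gtrsim N^{-18c}m\lambda^2$ throughout the window, for all $Y\in\cY$.
\end{lemma}

\begin{proof}
Fix $Y$. The next value of $\Gamma Z$ is the orthogonal projection of $\Gamma(Z+V)$ to the next space $\cU$. For any $U$, this projection lowers the squared norm by at most $\sum_i(\|w_i^{\mathsf T}U_i\|^2+\|U_iw_\bi\|^2)$. For $U=\Gamma Z$ this quantity is $\Op(\lambda^2)$ and has mean $O(F/m)$. For $U=\Gamma V$ it is $O(\|Vw\|_2^2)$.

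Since $\|Ew\|\prec1$ and $\|Zw\|\prec\lambda$, formula \eqref{eq:V} gives
\[
\|V\|_2\prec\lambda,\qquad\|Vw\|_2+\|V-V_0\|_2\prec1+\lambda\alpha .
\]
The last bound has second moment $\Op(1)$. Hence
\[
\partial F=2\ip{\Gamma Z}{\Gamma V}+\|\Gamma V\|_2^2-\mathrm{loss},\qquad0\le\mathrm{loss}\prec\lambda^2,\qquad\Ex\,\mathrm{loss}\prec1+F/m .
\]
Put $Q=\widehat{\Gamma Z}$, so that $\|Q\|_2\lesssim\sqrt F$. Then
\[
\ip{\Gamma Z}{\Gamma V}=2\re\tr\Theta ZQE+\tr\Sigma(EQE)_w .
\]
We have $\|ZQE\|_2\lesssim\lambda^3\sqrt F$, $\|ZQE\|_1\lesssim\lambda^2\sqrt{mF}$, $\|EQE\|_1\lesssim\lambda\sqrt{mF}$ and $\|(EQE)_w\|\prec\sqrt F$. By Lemma~\ref{lem:key}, \eqref{eq:uniform} and \eqref{eq:window}, the inner product has mean $\Op(\lambda\sqrt{F/m})$ and second moment $\Op(F(1+\lambda^6/m^2))$. Using $\Ex_0|\psi|\le1/\xi$, we obtain
\[
\Ex\,\partial F\ge\tfrac12\Ex_0\|\Gamma V_0\|_2^2-\Op\big(\lambda\sqrt{F/m}+\lambda^2/\xi\big).
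\]

Let $F_*$ be the value of $N^{-18c}m\lambda^2$ at $s_1$. By Lemma~\ref{lem:noise}, the drift is $\gtrsim N^{-8c}\lambda^2$ whenever $F\le F_*$. The jumps are $\Op(\sqrt m\lambda^2)=o(F_*)$. The martingale part has standard deviation
\[
\prec\ \lambda^4+m\lambda+\sqrt m\lambda^2\ \le\ m\lambda^2\xi^{-20}.
\]
There are $\asymp m$ steps between $4s_1$ and $2s_1$. By Doob's inequality and Fact~\ref{fact:barrier}, $F\ge F_*/2$ throughout the window, except with probability at most $\xi^{-30}$.

Finally, $\sqrt{F(Y)}$ is $O(\lambda\sqrt m)$-Lipschitz in $Y$. Take a union bound over an $N^{-10c}$-net of $\cY$. The net has $N^{O(c)}$ points, which is $o(\xi^{30})$ when $c$ is small in terms of $d$ and $k$.
\end{proof}

\begin{lemma}\label{lem:steer}
Whp, the distance $\zeta$ in \eqref{eq:cone} is $O(n/\xi)$ at the end of the window.
\end{lemma}

\begin{proof}
Suppose $\zeta\ge n/\xi$, and let $Y$ be as in \eqref{eq:cone}. The next distance is at most $\|\zeta Y+\partial(mD)\|_2$. So
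\[
\partial\zeta\le\partial\tau_1(Y)+\|\partial(mD)\|_2^2/(2\zeta).
\]
By Lemma~\ref{lem:moments}, the last term has mean $\Op(\lambda^2\xi/(nm))=\Op(\lambda/m)$.

For a uniformly random allowed step, Lemma~\ref{lem:moments} holds with $L=1$. The density of our step differs from that one by $-\kappa\varphi_Y$, up to $\Op(1/m)$ in $L^1$. Also $\partial\tau_1(Y)=\varphi_Y+\Op(\alpha)=\Op(1)$ and $\Ex_0|\varphi_Y|\alpha\prec\lambda/m$. Therefore
\[
\Ex\,\partial\zeta\le\ip{(\cT\hS-1)Y}D-\kappa F(Y)/m^2+\Op(\lambda/m).
\]
Since $\cP^*Y=Y$, the first term is $O(\xi^{-8}\beta/m)=O(n/m)$. Stop the process also if the bound of Lemma~\ref{lem:F} fails. Until then,
\[
\kappa F(Y)/m^2\gtrsim N^{-16c}n\xi^{5/2}/m,\qquad\text{so}\qquad\Ex\,\partial\zeta\le-n\xi^{9/4}/m .
\]

At all times $|\partial\zeta|\le\|\partial(mD)\|_2$. So the jumps of $\zeta$ are $\Op(1)$, and whp its martingale part is $\Op(\lambda)=o(n/\xi)$. By Lemma~\ref{lem:traces}(a), $\zeta\lesssim n\xi^2\log^2N$ when the window opens. The window has $\asymp m$ steps. Apply Fact~\ref{fact:barrier} to $-\zeta$.
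\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
By Section~\ref{sec:bounds}, only (G3) after the reset remains. Fix a block with $s_0\le s_1$, and let $J$ be the map \eqref{eq:J} at $s=s_1$. By Lemma~\ref{lem:traces}(b), it suffices to show that $\|J(mD)\|=o(\beta(s_0))$ just after the reset. Recall that $\beta(s_0)=n\omega_0+n\xi^4s_0/s_1$.

In the second and third copies, Lemma~\ref{lem:transfer}(a) gives $\|J\|\lesssim s_0/s_1$. This suffices, since $\|mD\|\lesssim n\xi^3$.

In the first copy, the reset leaves $mD=(1-\cP)\Xi+\zeta Y$, with $\|\Xi\|\lesssim n\xi^3$. From $J\cL_{s_1}=\cL_{s_0}$ and \eqref{eq:J} we get $J(1-\cL_{s_1})=\frac{s_0}{s_1}(1-\cL_{s_0})$. So by \eqref{eq:window} and Lemma~\ref{lem:steer},
\[
\|J(mD)\|\lesssim n\xi^3\Big(\frac{s_0}{s_1}+\omega_0\xi^{-8}\Big)+\frac{n\omega_0}\xi=o(\beta(s_0)).\qedhere
\]
\end{proof}

\section{Completing the lift and proof of Theorem~\ref{thm:lifts}}

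It remains to match the last ports and to return to graphs.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H$ be given by Proposition~\ref{prop:reduce}. For large $N$, Proposition~\ref{prop:good} gives a run of the process that ends in a good state. There $m\asymp n\xi^2$, and the majorant $E$ of the first copy has $\|E\|_2^2\lesssim m\omega\lesssim\xi^3$.

Complete each permutation by an independent uniformly random bijection between the remaining ports. By Schur orthogonality, the induced $U\in\cU$ has mean zero and covariance $1/m$ times the identity. Hence
\[
\Ex\|E\widehat UE\|_2^2\lesssim\|E\|_2^4/m\lesssim\xi^4/n=o(1).
\]
So some completion has $\|E\widehat UE\|<1$. The first copy has $z'=0$, and Lemma~\ref{lem:update}(b) gives $\std_\sigma(H)\succ0$. Proposition~\ref{prop:reduce} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lifts}]
Take a free generator $g_{C,v}$ for each atom $C$ and each $v\in V$. Put
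\[
P=\sum_C\ \sum_{(u,v):\,\{u,v\}\in A_C}e_ve_u^\dagger\;g_{C,v}^{-1}g_{C,u}.
\]
For $\sigma=(Q_{C,v})$, the eigenvalues of $\std_\sigma(P)$ are the new eigenvalues of the additive lift. In the left regular representation, which is equivalent to $\reg$, the polynomial $P$ is the adjacency operator of a graph on $V\times\F_d$. Map the string $v_1C_1\cdots C_lv_{l+1}$ to
\[
\big(v_{l+1},\ g_{C_l,v_{l+1}}^{-1}g_{C_l,v_l}\cdots g_{C_1,v_2}^{-1}g_{C_1,v_1}\,g\big).
\]
The word preceding $g$ is reduced, so this map is injective. It takes the edges at each string bijectively to the edges at its image. It is therefore an isomorphism from $X$ to the component of $(v_1,g)$. Hence $\spec(\reg(P))=\spec(X)$, and Theorem~\ref{thm:main} gives the lift.

Every component of the lift covers the sum graph, and so has the same largest eigenvalue. If this eigenvalue exceeds $\rho(X)$, it is not new. It is then simple, and the lift is connected. Every connected additive lift is covered by $X$~\cite[Section~3.4]{MO20}.
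\end{proof}

\begin{corollary}
The following hold for all sufficiently large $N$.
\begin{enumerate}
\item[(a)] Any given finite connected graph has an $N$-lift whose new eigenvalues lie in the spectrum of its universal cover.
\item[(b)] Given $a\ge a'\ge2$, there is a simple $(a,a')$-biregular bipartite graph on $(a+a')N$ vertices in which, apart from one copy each of $\pm\sqrt{aa'}$, every nonzero eigenvalue $\theta$ satisfies
\[
\sqrt{a-1}-\sqrt{a'-1}\le|\theta|\le\sqrt{a-1}+\sqrt{a'-1}.
\]
\item[(c)] The graph $X=C_4*C_4*C_4$ has a quotient on $4N$ vertices in which every eigenvalue except the largest is at most $\rho(X)$ in absolute value.
\item[(d)] Given matrix polynomials $P_1,\dots,P_l$ over $\F_d$, some $\sigma\in\mathfrak S_N^d$ has $\|\std_\sigma(P_j)\|\le\|\reg(P_j)\|$ for all $j$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), take one generator $g$ for each edge $\{u,v\}$, loops included. Apply Theorem~\ref{thm:main} to the sum of the terms $e_ve_u^\dagger g+e_ue_v^\dagger g^{-1}$. In the regular representation this sum is a disjoint union of copies of the universal cover. For (b), apply (a) to $K_{a,a'}$, whose eigenvalues are $\pm\sqrt{aa'}$ and $0$. For (c), apply Theorem~\ref{thm:lifts} to the three $4$-cycles on four points. Their sum has eigenvalues $6,-2,-2,-2$, and $2\le\rho(X)<6$. For (d), apply Theorem~\ref{thm:main} to the direct sum of the polynomials $\|\reg(P_j)\|^2-P_j^\dagger P_j$.
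\end{proof}

\begin{remark}
Part (b) makes no claim about the multiplicity of the eigenvalue $0$, which some definitions of Ramanujan bigraphs also prescribe.
\end{remark}

\end{document}
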